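\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\rem}{\mathrm{Rm}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{Finite topological type of gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a complete Ricci-flat four-manifold with square integrable
curvature is diffeomorphic to the interior of a compact manifold with
boundary. Nothing is assumed about holonomy, symmetry or volume growth. With
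results of Cheeger--Tian and Ozuch, this proves that finite energy, quadratic
curvature decay, finite second Betti number and finite topological type are
equivalent for these manifolds. We also show that all asymptotic cones of such
a manifold have the same dimension.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a complete, connected, noncompact Ricci-flat manifold of
dimension four, and let $r$ be the distance from a point $p$. We call $M$ a
gravitational instanton if its energy
$$\int_M|\rem|^2\,dV$$
is finite. Cheeger and Tian \cite{CT} proved that finite energy implies
\begin{equation}\label{decay}
|\rem|\le Cr^{-2}.
\end{equation}
We say that $M$ has finite topological type if it is diffeomorphic to the
interior of a compact manifold with boundary. When the energy is infinite this
can fail \cite{AKL}. Can it fail for a gravitational instanton? Can $M$ look
one dimensional at some large scales and two or three dimensional at others?
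We will answer both questions negatively.

The relation between energy and topology is the subject of a conjecture of
Sun--Zhang and Li--Sun; see \cite{SZ} and the introduction of \cite{Oz}.
Finite topological type is known for instantons with Euclidean volume growth
\cite{BKN}, and when the curvature decays faster than quadratically
\cite{Ab,Ka,Mi}. Sun and Zhang \cite{SZ} proved it for hyperk\"ahler
instantons by classifying their ends, and Li \cite{Li} studied the conformally
K\"ahler ones. The bound (\ref{decay}) alone does not restrict topology
\cite{LS}, and the finiteness theorems of \cite{ShaShen} for $\ric\ge0$ need
assumptions on volume. The closest result is due to Ozuch \cite{Oz}. He showed
that the energy is finite exactly when $b_2(M)$ is, and deduced finite
topological type in the hyperk\"ahler case from \cite{SZ}. Betti numbers do
not detect, for example, infinitely many multiple fibres in a collapsed end.
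Our main result is the following.

\begin{theorem}\label{main}
A complete Ricci-flat four-manifold that satisfies (\ref{decay}) has finite
topological type.
\end{theorem}

\begin{corollary}\label{equiv}
For a complete Ricci-flat four-manifold the following are equivalent: finite
energy, the bound (\ref{decay}), finite topological type, and $b_2<\infty$.
\end{corollary}

In particular $\pi_1(M)$ is then finitely presented. By contrast, complete
four-manifolds with $\ric>0$ can have infinitely generated fundamental group
\cite{WY}.

As in \cite{SZ}, we divide the argument according to the dimension of an
asymptotic cone. In sections 3 and 4 we will see that an end which has become
one or two dimensional at a large scale cannot open up again. In section 5 we
prove a Liouville theorem for the remaining case. Together these give the
following theorem.

\begin{theorem}\label{cones}
Let $M$ be as in Theorem \ref{main}, not flat and not of Euclidean volume
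growth. Then all its asymptotic cones have the same dimension
$d\in\{1,2,3\}$. If $d=1$, the cross-section of the end is an
infranilmanifold. If $d=2$, it is finitely covered by $S^3$, $S^1\times S^2$
or a torus bundle over the circle. If $d=3$, then
$|\rem|=O(r^{-3+\epsilon})$ for every $\epsilon>0$.
\end{theorem}

We do not address uniqueness of the asymptotic cone.

\section{Background and notation}

We begin with the results about energy and curvature decay that we need.

\begin{theorem}[Cheeger, Tian; Ozuch]\label{known}
Let $M$ be a complete Ricci-flat four-manifold. If its energy is finite, then
(\ref{decay}) holds \cite[Theorem 0.8]{CT}. If $b_2(M)<\infty$, then its
energy is finite \cite[Theorem A]{Oz}.
\end{theorem}

\begin{theorem}[Abresch; Kasue]\label{abresch}
A complete manifold with $|\rem|=O(r^{-2-\epsilon})$ for some $\epsilon>0$
has finite topological type \cite{Ab,Ka}.
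\end{theorem}

Put $t=\log r$ and $V(t)=e^{-4t}\vol B(p,e^t)$. By the Bishop--Gromov
inequality $V$ is nonincreasing. If its limit is positive, then $M$ is ALE
\cite{BKN,CN}. If $M$ is flat, it is a vector bundle over a closed manifold.
So from now on we assume that $M$ satisfies (\ref{decay}), is not flat, and
has $V(t)\to0$. Elliptic estimates give $|\nabla^j\rem|\le C_jr^{-2-j}$.

Quantities measured in $r^{-2}g$ will be called \emph{scaled}, and the sets
$\{t=\mathrm{const}\}$ will be called levels. We write $A\approx B$ if $A/B$
lies between two positive constants that do not depend on the scale.

\begin{definition}
An asymptotic cone is a pointed measured Gromov--Hausdorff limit $(Y,o,\mu)$
of $(M,r_i^{-2}g,p)$ with renormalized volume, where $r_i\to\infty$.
\end{definition}

We will just say ``cone'', although $Y$ need not be a metric cone. The set of
cones is compact and invariant under rescaling. We use $r$, $t$ and $V$ on $Y$
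as well, and put $Y^*=Y\setminus\{o\}$.

The next theorem is the collapsing theory of \cite{Fu,CFG}, applied at the
scale $r$ as in \cite[Section 2]{CT} and \cite{SZ}.

\begin{theorem}[Fukaya; Cheeger, Fukaya, Gromov]\label{cfg}
\leavevmode
\begin{enumerate}
\item Each component of $Y^*$ has a dimension $d\le3$. It is locally the
quotient of a smooth Ricci-flat ball, which we call a local model, by a local
isometry group whose Lie algebra is nilpotent of dimension $4-d$. The local
models are smooth limits of local covers of $M$, and $\mu$ is induced by their
volume.
\item Let $\mathcal K$ be a compact family of $d$ dimensional balls
$B(y,1/2)$ in cones, with $r(y)=1$. For every $\eta>0$ there is
$\epsilon>0$ with the following property. Suppose that
$U\subset\{r>1/\epsilon\}$ and that for all $x\in U$ the ball $B(x,r(x)/2)$,
rescaled by $1/r(x)$, is $\epsilon$-close to a member of $\mathcal K$. Then a
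neighbourhood of $U$ carries a pure $N$-structure with Lie algebra of
dimension $4-d$ and orbits of positive dimension. There is an invariant metric
$g'$ with $r^j|\nabla^j(g'-g)|\le\eta$ for $j\le5$.
\item On the frame bundle this structure is a fibration by nilmanifolds of
scaled diameter $\lambda\le\eta$. The scaled second fundamental form of the
fibres and the scaled geometry of the base, including its injectivity radius,
are bounded independently of $\eta$.
\item Along a sequence of such points $x_i\to\infty$, we have
$\lambda(x_i)\to0$ if and only if all limits at $x_i$ have dimension $d$. In
that case the orbit spaces converge smoothly, with their isotropy groups, and
the normalized Killing fields converge to those of the local models.
\end{enumerate}
\end{theorem}

The structure is pure because the limits of the frame bundles over
$\mathcal K$ form a compact family of manifolds of one dimension, $6+d$. The
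isotropy groups converge because close actions of $O(4)$ are conjugate
\cite{GK}.

If the Lie algebra is abelian, the structure is a local torus action. We then
write $\Lambda$ for its local system of period lattices and use the norm
$$\|X\|^2=r^{-2}|X|^2+|\nabla X|^2$$
on Killing fields. This norm changes by a bounded factor along a path of
bounded scaled length. By part 3, $\lambda$ is comparable to the covering
radius of $\Lambda$, and $V$ is comparable to its covolume.

The error $\eta$ in part 2 cannot be summed over infinitely many scales. We
will replace it with one that can.

\begin{lemma}\label{gb}
Consider a local torus action by isometries of $g'$, whose orbits in the frame
bundle have scaled diameter at most $\lambda$. The average $\bar g$ of $g$
satisfies $r^j|\nabla^j(\bar g-g)|\le C\lambda$ for $j\le3$. Suppose the torus
has dimension two, and let $D$ be a compact suborbifold of the orbit space
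over which all orbits are two dimensional. Then, in the metric $\bar g$,
\begin{equation}\label{GB}
\int_D|\II|^2\,dA+2\int_{\partial D}H\,d\ell\le
4\pi\chi(D)+C\int_D\lambda r^{-2}\,dA.
\end{equation}
Here $\II$ is the second fundamental form of the orbits, $\chi$ is the
orbifold Euler characteristic, $\partial D$ does not include mirrors, and $H$
is the outward mean curvature of the hypersurface over $\partial D$.
\end{lemma}

\begin{proof}
Every element of the torus is $\exp X$ with $\|X\|\le C\lambda$. Since $X$ is
Killing for $g'$, its higher scaled derivatives are also $O(\lambda)$. This
gives the first statement, and so the scalar curvature of $\bar g$ is
$O(\lambda r^{-2})$. Let $\rho$ be the area of the torus and $K$ the Gauss
curvature of the base. O'Neill's formula reads
$$R_{\bar g}=2K-2\Delta\log\rho-|\nabla\log\rho|^2-|\II|^2-|A|^2,$$
where $A$ is the integrability tensor. Integrate it and apply the
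Gauss--Bonnet and divergence theorems. The geodesic curvature of $\partial D$
and the normal derivative of $\log\rho$ add up to $H$.
\end{proof}

We also need two consequences of $\ric\ge0$. The first is the argument of Shen
and Sormani \cite{SS}.

\begin{lemma}\label{even}
$M$ has one end, and every closed immersed hypersurface has even intersection
number with every loop.
\end{lemma}

\begin{proof}
An odd intersection number defines a connected double cover that is trivial
outside a compact set, and so has two ends. By the splitting theorem a
Ricci-flat four-manifold with two ends is the product of $\R$ and a Ricci-flat
three-manifold. Hence it is flat.
\end{proof}

\begin{lemma}\label{conn}
For each cone, either $Y^*$ is connected or $Y$ is one dimensional. If no cone
is one dimensional, then any two points of a far out level of $M$, or of any
level of a cone, are joined by a path of uniformly bounded scaled length.
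\end{lemma}

\begin{proof}
Suppose $o$ separates $x$ from $y$ and $y'$, and $r(y)=r(y')$. Minimizing
geodesics from $x$ to $y$ and to $y'$ can be chosen to agree up to $o$.
Geodesics in $Y$ do not branch \cite{De}, so $y=y'$. Thus every component of
$Y^*$ is an interval. The second statement follows from the first by
compactness of the set of cones.
\end{proof}

\section{Ends with a one dimensional cone}

The difficulty in this section is that a circle in the cross-section may grow
linearly. A small error at each scale could then make it grow faster than $r$.
We will show that the other two directions shrink so quickly that Lemma
\ref{gb} rules this out.

\begin{theorem}\label{one}
If some cone is one dimensional, then all are, and the end of $M$ is
diffeomorphic to $\Sigma\times[0,\infty)$ with $\Sigma$ an infranilmanifold.
\end{theorem}

\begin{proof}
Fix a ray $\gamma$ from $p$. There are $r_i\to\infty$ such that the rescaled
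balls $B(\gamma(r_i),r_i/2)$ converge to an interval. Apply Theorem \ref{cfg}
to this interval, with a small $\eta$ to be fixed below. Let $R_i\le\infty$ be
maximal such that the balls around $\gamma(r)$ are $\epsilon$-close to the
interval for $r_i\le r<R_i$.

Along this part of $\gamma$ the manifold is $\Sigma\times I_i$, with $\Sigma$
an infranilmanifold and $g'=ds^2+g_s$. Since $\gamma$ minimizes, we can
arrange that $s\approx r$. After passing to a cover of bounded degree,
$\Sigma=\Gamma\backslash N$ and $g_s$ is left invariant. Put $\tau=\log s$,
let $\tau_i$ be its initial value, and let
$$\theta=s^{-1}\diam(\Sigma,g_s)\approx\lambda.$$
We have $\theta(\tau_i)\to0$.

Let $P$ be $s$ times the shape operator of $\Sigma\times\{s\}$, and $h=\tr P$.
Then $|P|\le C$. The Ricci curvature of $g'$ is $O(\eta s^{-2})$, and the
scalar curvature of $g_s$ is nonpositive. So the Riccati and Gauss equations
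give
$$\frac{dh}{d\tau}=h-|P|^2+O(\eta),\qquad h^2\le|P|^2+O(\eta).$$
Since $2h\le1+h^2$, on every interval of length $T$ we get
\begin{equation}\label{ode}
\int|P|^2\le(1+C\eta)T+C,\qquad \int h\ge\int|P|^2-C\eta T-C.
\end{equation}

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of
$\log\Gamma$ for $s^{-2}g_s$. This metric has bounded curvature, so its
structure constants are bounded. The set $\log\Gamma$ lies between two
lattices of bounded relative index. Hence $\lambda_3\approx\theta$ and
$\lambda_1\lambda_2\lambda_3\approx s^{-3}\vol(g_s)$.

\begin{claim}\label{two-decay}
For small $\eta$ we have
$\lambda_2\lambda_3\le C\theta(\tau_i)^2e^{-(\tau-\tau_i)/2}$ on $I_i$.
\end{claim}

\begin{proof}
Let $p_1\le p_2\le p_3$ be the eigenvalues of $P$. Almost everywhere
$$\frac{d}{d\tau}\log\frac{\vol(g_s)}{s^3\lambda_1}\le(h-3)-(p_1-1)
=p_2+p_3-2\le\sqrt2\,|P|-2.$$
Integrate, using (\ref{ode}), $2|P|\le1+|P|^2$ and $\sqrt2-2<-1/2$.
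\end{proof}

\begin{claim}\label{thin}
For small $\eta$ we have $\sup_{I_i}\theta\to0$.
\end{claim}

\begin{proof}
Otherwise, along a subsequence, $\theta$ reaches a fixed $\delta>0$ at a first
time $\tau=b_i$. Let $L$ be a large constant and let $a_i<b_i$ be the last
time at which $\theta=\delta/L$. By Claim \ref{two-decay},
$\lambda_2/\lambda_3\to0$ uniformly on $[a_i,b_i]$, and
$$\int_{a_i}^{b_i}\lambda_2\,d\tau\to0.$$

Because of this gap, the plane $\mathfrak a$ spanned by the two shortest
independent vectors of $\log\Gamma$ does not depend on $\tau\in[a_i,b_i]$. The
group $\Gamma$ is generated by elements of scaled length $O(\theta)$, and
conjugation by them changes norms by a bounded factor. So they preserve
$\mathfrak a$, and $\mathfrak a$ is an abelian ideal. It defines a local
$T^2$-action with orbits of scaled diameter $O(\lambda_2)$. The orbit space is
an annulus, in which $\Sigma\times\{s\}$ projects to a circle $c_\tau$ of
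length $\approx s\theta$.

Average $g$ over this torus only, and put $\Theta(\tau)=\int_{c_\tau}H\,d\ell$.
Inequality (\ref{GB}) gives
\begin{equation}\label{mono}
\Theta(\tau)\le\Theta(a_i)+o(1)\le C\delta/L+o(1)
\qquad\text{on }[a_i,b_i].
\end{equation}

Fix a large $T$. Since $|d\log\theta/d\tau|\le C$, we have $b_i-a_i\ge T$ if
$L$ is large. Now $d\log\theta/d\tau\le|P|-1$ and
$\theta(b_i-T)\le\theta(b_i)$. So the integral of $|P|$ over $[b_i-T,b_i]$ is
at least $T$, and the same is then true of $|P|^2$. By (\ref{ode}), for $T$
large and $\eta$ small, $h\ge1/2$ at some time $\tau$ in this interval. At
that time $sH=h+O(\eta)\ge1/4$ and $\theta\ge e^{-CT}\delta$. Hence
$\Theta(\tau)\ge c\delta$ with $c$ independent of $L$. For large $L$ this
contradicts (\ref{mono}).
\end{proof}

If $R_i<\infty$ for infinitely many $i$, Claim \ref{thin} shows that the
rescaled balls around $\gamma(R_i)$ converge to an interval. This contradicts
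the maximality of $R_i$. So $R_i=\infty$ for large $i$, and the product region
is the unique end of $M$. The claim also shows that every cone is one
dimensional.
\end{proof}

\section{Ends with a two dimensional cone}

In this section we assume that $M$ is oriented and that no cone is one
dimensional. Dimension cannot increase in a limit, so the two dimensional
cones form a compact set. Wherever $M$ is close to this set, Theorem \ref{cfg}
gives a local $T^2$-action. We use the metric $\bar g$ and denote the orbit
space by $B$.

Near a two dimensional orbit, $B$ is an orbifold. It may have cone points,
mirrors and corner reflectors. An element of the local fundamental group that
rotates the normal plane preserves the orientation of the orbit. It acts
freely on the orbit, so it acts by a translation. Therefore \emph{the Killing
fields have trivial monodromy around cone points}.

Near a one dimensional orbit, $B$ is $\R^3/SO(2)$ or $\R^3/O(2)$. We call the
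components of the set of one dimensional orbits \emph{bolts}. They are curves
in $\partial B$. In the second model the bolt ends at a corner where it meets
a mirror. By a mirror we mean a component of the closure of the set of mirror
points. Each bolt has a primitive generator $v\in\Lambda$ that vanishes on it,
and $\|v\|\approx1$ there. The same description applies to $Y^*$.

We first study the cones for which $Y^*$ is a closed strip, with one side a
bolt and the other a bolt or a mirror. In the second case we double $Y^*$
along the mirror, which turns corner reflectors into cone points. In $M$ this
corresponds to a local double cover. After doubling, the Killing fields are
globally defined. We write $v$ and $w$ for the generators of the two bolts. By
Lemma \ref{conn}, $\|v\|\approx\|w\|\approx1$ everywhere.

\begin{proposition}\label{strip}
Such a strip has no cone points or corner reflectors. If $v$ and $w$ are
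proportional, then $V(t)\to0$ on $Y$ as $t\to\infty$.
\end{proposition}

\begin{proof}
We use the classical reduction of the Einstein equations with two commuting
Killing fields \cite{Ha}. The twist constants vanish, because they vanish on a
bolt. So the local models have the form $g_B+G_{ab}\,d\phi^ad\phi^b$. With
$\rho=\sqrt{\det G}$ and a conformal coordinate $z$ for $g_B$,
\begin{equation}\label{weyl}
\Delta_B\rho=0,\qquad \dv_B(\rho\,G^{-1}\nabla G)=0,\qquad
(\nabla^2\log\rho)_{zz}=-\tfrac14\tr\big((G^{-1}G_z)^2\big).
\end{equation}

The scaled area between the levels $t$ and $t+1$ is bounded, so both ends of
the strip have infinite modulus. Its underlying Riemann surface is therefore
$\{\mathrm{Im}\,\zeta\ge0\}\setminus\{0\}$, with $o$ corresponding to $0$. The
function $\rho$ is positive and harmonic, and vanishes on the boundary. Hence
$$\rho=\mathrm{Im}\,Z,\qquad Z=a\zeta-b/\zeta,\qquad a,b\ge0.$$

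Suppose that $v$ and $w$ are proportional, and consider an end of the strip at
which $Z\to\infty$. There $(\mathrm{Re}\,Z,\rho)$ are conformal coordinates.
The Laplacian of the local models on invariant functions is a positive
multiple of the Laplacian of $\R^3$ in these cylindrical coordinates. Since
$\nabla v$ is skew,
$$\Delta\log|v|=|v|^{-2}\big(|\nabla v|^2-2|\nabla|v||^2\big)\ge0.$$
So $\log(|v|/\rho)$ is subharmonic outside a ball in $\R^3$. This holds across
the axis too, since the function is locally bounded above there. Its spherical
mean is a convex function of $1/|Z|$, and hence is bounded below at infinity.
It follows that
\begin{equation}\label{growth}
\max_{|Z|=R}|v|\ge cR\qquad\text{for large }R.
\end{equation}

We claim that $b=0$. If $b>0$ and $v,w$ are proportional, then (\ref{growth})
contradicts $|v|\le Cr$ near $o$. If they are independent, then
$\rho=c|v\wedge w|\le Cr^2$, which again forces $b=0$.

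So $\rho=a\,\mathrm{Im}\,\zeta$ has no critical points on the Riemann surface.
At a cone point of order $m\ge2$ with uniformizing coordinate $z$, this means
$$\log\rho=c_0+\mathrm{Re}(c_1z^m)+O(|z|^{m+1}),\qquad c_1\ne0.$$
By the second equation in (\ref{weyl}), the first nonconstant Taylor term of
$G$ is harmonic. It is invariant under the rotation, so its degree is at least
$m$. The right side of the third equation is then $O(|z|^{2m-2})$, while the
left side has a nonzero term in $z^{m-2}$. Hence there are no cone points.

Finally, let $v,w$ be proportional and suppose $V\ge c>0$. Since
$\mu=\rho\,dA$, each region $\{t_0\le t\le t_0+1\}$ contains a point with
$\rho\ge cr^2$. The function $\arg\zeta$ is bounded, harmonic and constant on
each side, so its scaled gradient is bounded. The same is then true of
$\log|\zeta|$. Thus $|\zeta|\ge cr^2$ everywhere, and
$|v|\le C|Z|^{1/2}$. This contradicts (\ref{growth}).
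\end{proof}

\begin{theorem}\label{two}
If some cone is two dimensional, then all are. The end of the orbit space is
then a half-cylinder, or a half-strip each of whose sides is a bolt or a
mirror. It has no cone points or corner reflectors.
\end{theorem}

\begin{proof}
Let $I$ be a far out interval of levels, possibly unbounded, on which the
rescaled manifold is $\epsilon$-close to the set of two dimensional cones. Let
$B$ be the orbit space of a connected invariant neighbourhood of $\{t\in I\}$.
By Lemma \ref{conn} we may regard $\lambda$ as a function of $t$, up to
bounded factors. Our goal is to show that for small $\eta$
\begin{equation}\label{noreopen}
\lambda(t')\le C\lambda(t)\qquad\text{for all }t\le t'\text{ in }I,
\end{equation}
with $C$ independent of $I$.

\begin{claim}\label{top}
Every closed curve in $B$, and every compact arc with endpoints in
$\partial B$, has even intersection number with every loop. No mirror is
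compact. The number of bolts that meet $\{t\in I\}$ is bounded independently
of $I$.
\end{claim}

\begin{proof}
Put the curve or arc in general position and make it orthogonal to
$\partial B$. Its preimage is a closed immersed hypersurface. Loops in $B$
lift to loops in $M$, because orbits are connected. So the first statement
follows from Lemma \ref{even}.

The preimage of a compact mirror is also a closed immersed hypersurface. A
short path that crosses it once joins two points of one orbit, and can be
closed up in that orbit. This contradicts Lemma \ref{even}.

It follows that each component of $\partial B$ contains at most one bolt. If
some component is a circle, it is the only component, by the first statement.
A noncompact component that meets $\{t\in I\}$ must cross a collar at an
endpoint of $I$, or cross all sufficiently high levels. The bounded geometry
of $B$ bounds the number of these components.
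\end{proof}

Cut $I$ at the infimum and supremum of $t$ on each bolt, and at the levels of
the endpoints of the bolts. This gives a bounded number of intervals $J$. Over
each of them, either there are no bolts, or some bolt meets every level and no
bolt ends. Since $\lambda$ changes by a bounded factor over a bounded range of
levels, it is enough to prove (\ref{noreopen}) on each $J$. We may also remove
a piece of fixed length at each finite end of $J$, and we do so without
changing notation.

\begin{claim}\label{nobolt}
If there are no bolts over $J$, then
$\lambda(t')\le Ce^{-(t'-t)/2}\lambda(t)$ for $t\le t'$ in $J$. If $J$ is
unbounded, the end of $B$ is as in the theorem.
\end{claim}

\begin{proof}
Over $J$ the orbifold $B$ has bounded scaled geometry, and $r|\II|$ is bounded
and has bounded scaled gradient. Given $[t,t']\subset J$, choose a connected
suborbifold $D$ that contains these levels and lies within a bounded range of
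them. By compactness we can choose it so that $\partial D$ has bounded scaled
length and curvature. Then (\ref{GB}) gives
\begin{equation}\label{chi}
\int_D|\II|^2\,dA-4\pi\chi(D)\le C+C\int_t^{t'}\lambda.
\end{equation}

Let $q$ be the maximum of $r|\II|$ on a level. Then $r|\II|\ge q/2$ on a disc
of scaled area at least $cq^2$. Since $\chi(D)\le1$ and $\lambda\le\eta$, we
get
$$\int_t^{t'}q^4\le C+C\eta(t'-t).$$
We have $q\le\frac18+8^3q^4$. For small $\eta$ this gives
$\int_t^{t'}q\le\frac14(t'-t)+C$.

A Killing field $X$ of the torus satisfies $|\nabla\log|X||\le|\II|$. So along
a ray from $p$, its length changes by a factor of at most $Ce^{(t'-t)/2}$.
Away from bolts $\|X\|\approx|X|/r$, and the first statement follows.

Now $\lambda$ is integrable, so (\ref{chi}) gives $\chi(D)\ge-C$ however large
$t'$ is. This bounds the first Betti number and the numbers of cone points,
corner reflectors and mirrors. Since $M$ has one end, the second statement
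follows from the classification of surfaces.
\end{proof}

\begin{claim}\label{bolt}
If a bolt meets every level of $J$, then over $J$ the orbit space is a strip
without cone points or corner reflectors, and (\ref{noreopen}) holds on $J$.
\end{claim}

\begin{proof}
Consider a limit $Y$ taken as $\eta\to0$, at levels whose distance from the
ends of $J$ tends to infinity. By Lemma \ref{conn} the surface $Y^*$ has two
ends. Only finitely many bolts meet a given level, so some bolt joins the two
ends. No bolt has an endpoint.

The intersection property of Claim \ref{top} passes to $Y^*$. It also holds
for proper noncompact arcs, since their tails can be redirected to end on the
bolt, far from a given loop. By duality $H_1(Y^*;\mathbb Z_2)=0$. So $Y^*$ is
a strip of the kind considered in Proposition \ref{strip}, and it has no cone
points or corner reflectors.

By part 4 of Theorem \ref{cfg}, for small $\eta$ the same description holds
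for $B$ over every subinterval of $J$ of a fixed large length. Choose arcs
across $B$ at regular intervals. Consecutive arcs bound rectangles, so $B$ is
a strip over all of $J$.

After doubling, if necessary, we have a fixed lattice $\Lambda$ and primitive
vectors $v,w\in\Lambda$. Let $\|\cdot\|_t$ be the norm at a point of level $t$
and put $y(t)=\|v\wedge w\|_t$. Then
$$\|v\|_t\approx\|w\|_t\approx1,\qquad y(t)\approx|{\det}_\Lambda(v,w)|\,V(t).$$
There are $y_0,T>0$ such that for small $\eta$
\begin{equation}\label{half}
y(t)\le y_0\quad\Longrightarrow\quad V(t+T)\le V(t)/2.
\end{equation}
If not, let $y_0\to0$, $\eta\to0$ and $T\to\infty$. We obtain a limit in which
$v$ and $w$ are proportional and $V$ is bounded below. This contradicts
Proposition \ref{strip}.

Since $V$ is nonincreasing, $J$ splits into an initial part where $y\ge cy_0$
and a final part where $y\le y_0$. Either part may be empty. On the initial
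part $v,w$ form a uniformly nondegenerate basis. So the norms $\|\cdot\|_t$
are uniformly equivalent there, and (\ref{noreopen}) holds.

On the final part, complete $v$ to a basis $v,e$ of $\Lambda$. Define
$\alpha(t)$ by requiring $e-\alpha(t)v$ to be orthogonal to $v$ for
$\|\cdot\|_t$. Then $\|e-\alpha(t)v\|_t\approx V(t)$. The norms at nearby
levels are comparable, so $|\alpha(t')-\alpha(t)|\le CV(t)$ for
$t\le t'\le t+1$. By (\ref{half}) these errors sum geometrically, and the same
estimate holds for all $t'\ge t$. For $\xi$ in the dual lattice,
$$\|\xi\|_t\approx|\xi(v)|+\frac{|\xi(e)-\alpha(t)\xi(v)|}{V(t)}.$$
Since $V(t')\le V(t)$, we get $\|\xi\|_t\le C\|\xi\|_{t'}$. The covering
radius of a plane lattice is comparable to the reciprocal of the length of the
shortest nonzero dual vector. This proves (\ref{noreopen}).
\end{proof}

Now take levels $t_i\to\infty$ at which $M$ converges to a two dimensional
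cone. Let $I_i$ be the maximal interval as above that starts at $t_i$. We have
$\lambda(t_i)\to0$, so $\sup_{I_i}\lambda\to0$ by (\ref{noreopen}). By part 4
of Theorem \ref{cfg}, every limit taken at levels in $I_i$ is two dimensional.
By maximality $I_i$ is unbounded for large $i$, and all cones are two
dimensional. Claims \ref{nobolt} and \ref{bolt}, applied to the unbounded
interval $J$, describe the end.
\end{proof}

\section{Flatness of three dimensional cones}

Assume now that $M$ is oriented and that all its cones are three dimensional.
By Theorem \ref{cfg} the whole end carries a local circle action. Let $X$ be
its generator of period one, which is defined up to sign. It has no zeros, and
neither do its normalized limits, which we also call $X$. By compactness,
\begin{equation}\label{size}
|X|\approx rV,\qquad|\nabla X|\le CV,
\end{equation}
both on the end of $M$ and on every cone.

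We will twice use the fact that a Ricci-flat four-manifold is flat at any
point where $\rem(\cdot,\cdot,\cdot,e)=0$ for some $e\ne0$. This holds because
the forms $(e'\wedge e)^\pm$ span $\Lambda^\pm$.

\begin{lemma}\label{vdecay}
There is $T$ such that $V(t+T)\le V(t)/2$ for all large $t$.
\end{lemma}

\begin{proof}
Otherwise $V$ is constant on some cone $Y$. On its local models we have
$\Delta r^2\le8$, and equality must hold because $V$ is constant. So $r^2$ is
smooth, and Bochner's formula gives $\nabla^2r^2=2g$. Hence the local models
are flat, and $r=|x|$ in suitable Euclidean coordinates.

The field $X$ preserves $r$, so $X=Ax$ with $A$ skew. Its length has a
positive minimum on the compact level $\{r=1\}$. A local minimum of a
quadratic form on a sphere is a global one, so $A$ is invertible. Therefore
$dr\wedge X^\flat\wedge dX^\flat$ is a nonzero constant times $r\,dV$.

On the end of $M$ put $\beta=X^\flat/|X|^2$, using the metric $\bar g$. The
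form $\beta\wedge d\beta=|X|^{-4}X^\flat\wedge dX^\flat$ is globally defined.
It is closed, because $d\beta$ is basic and the orbit space has dimension
three. So
$$\int_Md\varphi\wedge\beta\wedge d\beta$$
has the same value for all cut off functions $\varphi$ that are supported in
the end and equal to $1$ near infinity. Choose them to converge to a monotone
function of $r$ on $Y$, at the levels $t_i$ that define $Y$. By (\ref{size})
and the previous paragraph, the integral then has absolute value
$\approx V(t_i)^{-1}$. This tends to infinity, which is a contradiction.
\end{proof}

The differential inequality in the next proof is of the kind used by Israel
and Robinson for black hole uniqueness. For instantons with a circle symmetry,
identities of this kind are developed in \cite{AADNS}.

\begin{proposition}\label{flat}
On every cone the local models are flat and $X$ is parallel.
\end{proposition}

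\begin{proof}
Let $F_{ab}=\nabla_aX_b$, and choose the sign of the curvature tensor so that
$\nabla_cF_{ab}=R_{abcd}X^d$. The self-dual part $F^+$ is a harmonic
$2$-form. Since $W^+$ is divergence free,
$$\nabla_cF^+_{ab}=W^+_{abcd}X^d,\qquad
\Delta F^+_{ab}=W^+_{abcd}F^{+cd}.$$
Put $f=|X|^2$ and $E_a=4f^{-1}F^+_{ab}X^b$. In an orthonormal frame whose
first vector is along $X$, one checks that the self-dual part of
$\frac12(E^cX^d-E^dX^c)$ is $F^{+cd}$. Thus $\mathcal LF^+=0$, where
$\mathcal L=\Delta-\nabla_E$.

It follows that $\mathcal L|F^+|^2=2|\nabla F^+|^2$. Harmonic self-dual forms
satisfy the refined Kato inequality
$|\nabla F^+|^2\ge\frac32|\nabla|F^+||^2$ \cite{Se}. So $u=|F^+|^{1/2}$
satisfies $\mathcal Lu\ge0$ where it is positive.

Write $E=(\nabla f+\omega)/f$, where $\omega_a=2({*F})_{ab}X^b$. The form
$f^{-2}\omega$ is a constant multiple of $*(\beta\wedge d\beta)$, so it is
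divergence free. Hence, for any function $\psi$,
$$f^{-1}\mathcal L\psi=\dv\big(f^{-1}\nabla\psi-\psi f^{-2}\omega\big).$$
The quantities $u$, $f$ and $\omega$ do not depend on the sign of $X$, so they
descend to $Y^*$.

By Lemma \ref{vdecay}, on $Y$ we have $V\to0$ at infinity and $V\to\infty$ at
$o$. By (\ref{size}), $u\le CV^{1/2}$. Fix $\delta>0$ and let
$\psi=\max(u-\delta,0)$. It vanishes for large $r$, and
$f^{-1}\mathcal L\psi$ is a nonnegative measure. Let $\varphi$ be a cut off
function with bounded scaled derivatives, equal to $0$ for $r\le s$ and to $1$
for $r\ge2s$. The region $\{s\le r\le2s\}$ has measure at most $Cs^4V$, where
$V=V(\log s)$. By (\ref{size}),
\begin{align*}
\int\varphi f^{-1}\mathcal L\psi\,d\mu
&=\int\psi\big(\dv(f^{-1}\nabla\varphi)
+f^{-2}\langle\omega,\nabla\varphi\rangle\big)\,d\mu\\
&\le CV^{1/2}\cdot s^{-4}V^{-2}\cdot s^4V=CV^{-1/2}.
\end{align*}
Letting $s\to0$ gives $\mathcal L\psi=0$ on $Y^*$. Since $\psi\ge0$ vanishes
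somewhere and $Y^*$ is connected, the strong maximum principle gives $\psi=0$.
As $\delta$ was arbitrary, $F^+=0$. Reversing the orientation gives $F^-=0$.
So $X$ is parallel, and $\rem(\cdot,\cdot,\cdot,X)=0$.
\end{proof}

It remains to turn this into a rate of decay. We follow a standard method;
compare \cite{BKN,Mi}.

\begin{theorem}\label{three}
If all cones are three dimensional, then $|\rem|=O(r^{-3a})$ for every $a<1$.
\end{theorem}

\begin{proof}
Proposition \ref{flat} gives $|\rem|=o(r^{-2})$. On every cone $|X|$ is
constant, so (\ref{size}) gives $V(t+T)\ge ce^{-T}V(t)$ there, with $c$
independent of the cone and of $T$. For each fixed $T$ the same holds far out
in $M$, with $c/2$ in place of $c$. Iterating, for every $\nu<3$ we get
$$\vol B(p,R)\ge c_\nu(R/s)^\nu\,\vol B(p,s),\qquad R\ge s\ge1.$$

For $0<a<1$ let $h_a$ be the Green potential of $(1+r)^{-2-a}$. The Green
function estimate of Li and Yau \cite{LY}, with $\nu>2+a$, gives
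$$h_a(x)\approx\int_0^\infty\frac{s}{\vol B(x,s)}
\int_{B(x,s)}(1+r)^{-2-a}\,dV\,ds\approx(1+r(x))^{-a}.$$
So $\Delta h_a\le-cr^{-2}h_a$ for large $r$.

By the refined Kato inequality for $W^\pm$ \cite{GL}, the function
$u=|W^\pm|^{1/3}$ satisfies $\Delta u\ge-C|\rem|u$ weakly. Outside a large
ball, $h_a$ and $h_{1/2}$ are positive supersolutions of the operator
$\Delta+C|\rem|$. Also $u=O(r^{-2/3})=o(h_{1/2})$. The maximum principle gives
$u\le Ch_a+\epsilon h_{1/2}$ for every $\epsilon>0$, with $C$ independent of
$\epsilon$. Hence $u=O(r^{-a})$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorems \ref{main} and \ref{cones}]
We may keep the assumptions of section 2. Suppose first that $M$ is oriented.
By Theorems \ref{one} and \ref{two}, all cones have the same dimension $d$. If
$d=1$ we use Theorem \ref{one}. If $d=3$ we use Theorems \ref{three} and
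\ref{abresch}.

Let $d=2$. The end of the orbit space is described in Theorem \ref{two}, and
it has infinite modulus. So it is conformally a punctured disc or half-disc,
with a coordinate $\zeta$. The function $-\log|\zeta|$ is even across bolts
and mirrors. It therefore lifts to a smooth proper function without critical
points on the end of $M$, and the end is a product. Up to a double cover, its
cross-section is a torus bundle or a union of two solid tori.

If $M$ is not orientable, pass to the orientation cover, whose cones have the
same dimensions as those of $M$. Theorem \ref{one} does not use orientation,
and the curvature decay of Theorem \ref{three} descends to $M$. If $d=2$, we
construct the local torus action on $M$ and lift it. The deck involution acts
conformally or anticonformally on the end of the orbit space. We can choose
$\zeta$ so that it preserves $|\zeta|$ near the puncture, and then the product
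structure descends.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
Finite energy implies (\ref{decay}) by Theorem \ref{known}. This implies
finite topological type by Theorem \ref{main}, and hence $b_2<\infty$. By
Theorem \ref{known} again, $b_2<\infty$ implies finite energy.
\end{proof}

\end{document}
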